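\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rp}{\R^{+}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title[The Perron-Frobenius eigenvalue in a random medium]{The Perron-Frobenius Eigenvalue of a Homogeneous, Monotone Function in a Random Medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A homogeneous, monotone self-map of $(\Rp)^n$ with a strongly connected graph has a positive eigenvector, so that its iterates have a growth rate. We show that the growth rate still exists on the infinite lattice $\Z^d$, for irreducible functions whose coefficients are independent random variables with compact, connected support. No convexity is assumed. More generally, a stationary topical function which depends continuously on such a medium has a deterministic cycle time whenever its orbit is uniformly Lipschitz. It follows that coercive Hamilton-Jacobi equations, of first order or viscous, homogenise in these media, in every dimension and whatever the shape of the Hamiltonian. For monotone two-phase media the same is true at all but countably many densities.
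\end{abstract}
\maketitle

\section{Introduction and statement of main results}

This section states the results and places them in the literature. The proofs occupy \S\ref{s-local} and \S\ref{s-exist}.

\subsection{The Perron-Frobenius theorem on a lattice}

Let $\Rp$ denote the positive reals. A map $F:(\Rp)^n\to(\Rp)^n$ is \emph{homogeneous} if $F(ty)=tF(y)$ for all $t>0$, and \emph{monotone} if it preserves the product order. Its graph has an edge $i\to j$ when $F_i(y)\to\infty$ as $y_j\to\infty$, the other coordinates being fixed.

\begin{theorem}[Gaubert and Gunawardena, \cite{GG}]\label{t-gg}
A homogeneous, monotone function whose graph is strongly connected has an eigenvector in $(\Rp)^n$.
\end{theorem}

The eigenvalue is then the growth rate $\lim_k (F^k(y)_i)^{1/k}$, whose logarithm is called the \emph{cycle time}. Two problems raised in \cite{GG} are to carry the theory to infinite dimensions and to decide when the cycle time exists in the absence of an eigenvector. In finite dimensions it exists for functions definable in an o-minimal structure, \cite{BGV}, but not for all stochastic games with compact action sets, \cite{Vig}. Random products of maps of $\R^n$ are studied in \cite{BM}.

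The two problems meet when $F$ acts on a lattice and has random coefficients. Eigenvectors of controlled growth cannot then be expected, even in convex problems, \cite{LS03}. The existence of the growth rate is the basic question of stochastic homogenisation.

Let $\Omega$ be a compact metric space carrying a probability measure. A \emph{medium} is a family $\omega=(\omega_z)_{z\in\Z^d}$ of independent variables with this law. We call the medium \emph{connected} if $\Omega$ is connected and is the support of the law. Any bounded real variable whose support is an interval gives an example.

Let $N=\{z\in\Z^d: |z|\le R\}$, where $R\ge1$ and $|\cdot|$ is the Euclidean norm. Let $\Phi:\Omega^N\times(\Rp)^N\to\Rp$ be continuous, and homogeneous and monotone in its second argument. It defines a self-map of $(\Rp)^{\Z^d}$,
\[
F_\omega(y)_x=\Phi\big((\omega_{x+z})_{z\in N},\,(y_{x+z})_{z\in N}\big).
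\]
We say that $F$ is \emph{irreducible} if there is $c>0$ such that, for all $\omega$ and $y$,
\begin{equation}\label{e-irr}
F_\omega(y)_x\ge c\,y_{x'}\qquad\text{whenever } |x-x'|\le 1 .
\end{equation}
The same formula defines a function on the torus $(\Z/n\Z)^d$, using the variables $\omega_z$ with $z\in\{0,\dots,n-1\}^d$. By \eqref{e-irr} and Theorem~\ref{t-gg}, this function has an eigenvalue $\lambda_n(\omega)$.

\begin{theorem}[Perron-Frobenius theorem in a random medium]\label{t-pf}
If the medium is connected and $F$ is irreducible, there is a deterministic $\lambda\in\Rp$ such that, almost surely,
\[
\lim_{k\to\infty}\big(F_\omega^k(\mathbf 1)_x\big)^{1/k}=\lambda\qquad\text{for all } x\in\Z^d .
\]
Moreover, $\lambda_n\to\lambda$ in probability.
\end{theorem}

We write $\vee$ and $\wedge$ for maximum and minimum. An example on $\Z^2$, with $\omega_x$ uniform in $[0,1]$, is
\[
F_\omega(y)_x=e^{\omega_x}\Big(\tfrac1{10}\sum_{|z|\le1}y_{x+z}
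+(y_{x+e_1}\vee y_{x-e_1})\wedge(y_{x+e_2}\vee y_{x-e_2})\Big).
\]
In logarithmic coordinates this function is neither convex nor concave. Other examples come from the percolation games of Garnier and Ziliotto, \cite{GZ}, in which two players move a token through a lattice of random rewards. They proved that the average value converges when the rewards are independent and the game is \emph{oriented}, so that the token always advances in a fixed direction. Theorem~\ref{t-pf} covers games in which the maximiser has actions which force any step of length at most $1$. Such games are never oriented.

\subsection{Bounded orbits and cycle times}\label{s-orbits}

Theorem~\ref{t-gg} rests on the fact that an orbit which is bounded in Hilbert's projective metric yields an eigenvector, \cite{Nus,GG}. Theorem~\ref{t-pf} has a similar origin, which is best described after taking logarithms.

Let $X$ be $\Z^d$ or $\R^d$. Let $\Lip$ be the space of Lipschitz functions $X\to\R$, and $\Lip_\Lambda$ the subset with constant at most $\Lambda$. For $z\in\Z^d$, put $(\tau_zu)(x)=u(x+z)$ and $(\tau_z\omega)_y=\omega_{y+z}$. A \emph{random topical function} is a family of maps $f_\omega:\Lip\to\Lip$, indexed by $\omega\in\Omega^{\Z^d}$, with three properties.
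\begin{itemize}
\item[(T1)] $f_\omega$ is monotone, and $f_\omega(u+c)=f_\omega(u)+c$ for $c\in\R$.
\item[(T2)] $f_{\tau_z\omega}(\tau_zu)=\tau_zf_\omega(u)$ for $z\in\Z^d$.
\item[(T3)] For each $\Lambda$, the map $(\omega,u,x)\mapsto f_\omega(u)(x)$ is continuous on $\Omega^{\Z^d}\times\Lip_\Lambda\times X$.
\end{itemize}
In (T3), $\Omega^{\Z^d}$ has the product topology and $\Lip_\Lambda$ has that of locally uniform convergence. The range of interaction need not be finite.

For $p\in\R^d$, let $\ell_p(x)=p\cdot x$. We say that the orbit of $\ell_p$ is \emph{bounded} if some $\Lip_\Lambda$ contains $f^k_\omega(\ell_p)$ for all $k\ge0$ and all $\omega$. On a finite connected graph, a bound on the Lipschitz constant is equivalent to a bound in the Hilbert semi-norm.

\begin{theorem}\label{t-main}
Let $f$ be a random topical function in a connected medium. If the orbit of $\ell_p$ is bounded, there is a deterministic $h(p)\in\R$ such that, almost surely, for every $A>0$,
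\begin{equation}\label{e-main}
\lim_{k\to\infty}\ \sup_{|x|\le Ak}\Big|\frac{f^k_\omega(\ell_p)(x)-p\cdot x}{k}-h(p)\Big|=0 .
\end{equation}
\end{theorem}

The hypothesis on the orbit cannot be dropped: on $\Z^d$, the function $f_\omega(u)(x)=u(x)+\omega_x$ has a random cycle time. For disconnected media we have the following.

\begin{theorem}\label{t-two}
Let $\Omega=\{0,1\}$. Let $f$ be a random topical function which is monotone in $\omega$ and for which the orbit of $\ell_p$ is bounded. Then \eqref{e-main} holds almost surely, with a deterministic $h(p)$, for all but countably many values of the density $\theta=\PP(\omega_0=1)$.
\end{theorem}

\subsection{Hamilton-Jacobi equations}

Let $\sigma\ge0$ and consider, on $(0,\infty)\times\R^d$, the equation
\begin{equation}\label{e-hj}
\partial_tu^\varepsilon-\varepsilon\sigma\Delta u^\varepsilon+H(Du^\varepsilon,x/\varepsilon,\omega)=0 .
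\end{equation}
We assume that $H$ is continuous on $\R^d\times\R^d\times\Omega^{\Z^d}$ and that $H(p,x+z,\omega)=H(p,x,\tau_z\omega)$ for $z\in\Z^d$. We also assume that $H$ is Lipschitz in $(p,x)$ for bounded $p$, uniformly in $\omega$, and that one of the following holds.
\begin{itemize}
\item[(a)] $\sigma=0$, and $\inf_{x,\omega}H(p,x,\omega)\to\infty$ as $|p|\to\infty$.
\item[(b)] $\sigma>0$, and there are $\gamma>1$ and $C>0$ such that
\begin{gather*}
C^{-1}|p|^\gamma-C\le H\le C(|p|^\gamma+1),\\
|D_xH|\le C(|p|^\gamma+1),\qquad |D_pH|\le C(|p|^{\gamma-1}+1).
\end{gather*}
\end{itemize}
The equation \emph{homogenises} if there is a deterministic, continuous $\overline H$ with the following property. Almost surely, for every uniformly continuous initial datum, the viscosity solution $u^\varepsilon$ converges locally uniformly, as $\varepsilon\to0$, to the solution of $\partial_tu+\overline H(Du)=0$ with the same datum.

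\begin{theorem}[Homogenisation without convexity]\label{t-hj}
In a connected medium, \eqref{e-hj} homogenises. If $\Omega=\{0,1\}$ and $H$ is monotone in $\omega$, it homogenises for all but countably many densities.
\end{theorem}

With $\sigma=0$, for instance, one may take
\[
H(p,x,\omega)=H_0(p)+\sum_z\omega_z\,\varphi(x-z),
\]
where $H_0$ is \emph{any} coercive, locally Lipschitz function, $\varphi$ is Lipschitz with compact support, and the $\omega_z$ are uniform in $[0,1]$.

When $H$ is convex in $p$, homogenisation holds in all stationary ergodic media. This is due to Souganidis, \cite{Sou}, and Rezakhanlou and Tarver, \cite{RT}, and in the viscous case to Lions and Souganidis, \cite{LS05}, and Kosygina, Rezakhanlou and Varadhan, \cite{KRV}. Convexity is unnecessary for first order equations when $d=1$, \cite{ATY,Gao}. For $d\ge2$, Ziliotto showed that ergodicity is not enough, \cite{Zil}. The failure can be produced near any strict saddle point of the Hamiltonian, \cite{FS}, and it survives viscosity, \cite{FFZ}. In particular, independence cannot be replaced by ergodicity in Theorem~\ref{t-main}.

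These counterexamples have long-range correlations, which leaves the question of whether independence restores homogenisation. The closest earlier results assume a finite range of dependence together with a condition on the shape of $H$. Armstrong and Cardaliaguet require positive homogeneity in $p$, \cite{AC}. Feldman and Souganidis require strictly star-shaped sublevel sets, \cite{FS}. Davini, Saona and Ziliotto require oriented dynamics, \cite{DSZ}. As far as we know, Theorem~\ref{t-hj} is the first result in non-periodic, independent media of dimension $d\ge2$ which needs no such condition.

\subsection{Summary and conclusions}

The proof has two parts. The first shows that the growth rate over $k$ steps, started from slope $p$, is concentrated near its mean $h_k(p)$. It uses Talagrand's inequality, \cite{Tal}, and the averaging device of Benjamini, Kalai and Schramm, \cite{BKS}, arranged as a sharp threshold argument in the manner of Friedgut and Kalai, \cite{FK}. Chatterjee has used similar tools for monotone growth models, \cite{Cha}. This is where connectedness matters.

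The concentration is weak, and it does not by itself make $h_k(p)$ converge. A rare region may hold a player for an arbitrarily long time, and rarer regions keep appearing as $k$ grows. The second part deals with this by considering a whole convex set $P$ of slopes. Suppose that at one large scale \emph{every} slope in $P$ grows at rate less than $\mu$, and that at each later scale \emph{some} slope in $P$ does. Then every slope in $P$ has limiting rate at most $\mu$, because a barrier can be turned towards the good slope around each rare region (Proposition~\ref{p-key}). This statement and its dual, applied to a ball of the right radius, force convergence. The induction on scales, with at most one bad region at each step, is of the kind introduced by Fr\"ohlich and Spencer, \cite{FrS}. The new ingredients are the use of the slope and the choice of the ball.

We do not obtain homogenisation for every law with a finite range of dependence. In particular, we do not know whether the exceptional densities of Theorem~\ref{t-two} occur. Nor does the method give a rate of convergence. In these respects our results do not contain those of \cite{AC,FS,DSZ}.

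\section{Local models and concentration}\label{s-local}

\subsection{The local framework}

We first work with a special class of functions, by which all others will be approximated in \S\ref{s-approx}. Let $B(x,r)$ be the closed Euclidean ball. An inequality ``on $B(x,r)$'' refers to the points of $X$ in that ball. Let $U=(U_z)_{z\in\Z^d}$ be independent and uniform in $[0,1]$.

A \emph{local model} is a family $g=g_U$ of self-maps of the set of locally bounded functions on $X$, for which there are constants $R\ge d$, $L>0$ and $C_0$ such that:
\begin{itemize}
\item[(L1)] if $u\le v+c$ on $B(x,R)$, where $c\in\R$, then $g(u)(x)\le g(v)(x)+c$;
\item[(L2)] $g_{\tau_zU}(\tau_zu)=\tau_zg_U(u)$ for $z\in\Z^d$;
\item[(L3)] $|g_U(u)(x)-g_{U'}(u)(x)|\le L\max_{|z-x|\le R}|U_z-U'_z|$;
\item[(L4)] $g(0)\le C_0$, and $g(u)(x)\ge u(y)-C_0$ whenever $|x-y|\le1$.
\end{itemize}
By (L1), $g$ is monotone, commutes with the addition of constants and is nonexpansive in the supremum norm. Put
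\[
W_k(p,x)=\frac{g^k(\ell_p)(x)-p\cdot x}{k},\qquad h_k(p)=\EE\,W_k(p,0).
\]
By (L2), the law of the field $W_k$ is invariant under translation of $x$ by $\Z^d$. Slopes will range over a fixed bounded set. The letters $C$ and $c$ denote positive constants which may depend on this set and on the model, but never on the scales.

\begin{lemma}\label{l-basic}
A local model has the following properties.
\begin{itemize}
\item[(i)] $g^k$ satisfies \textup{(L1)} with $Rk$ in place of $R$. The variable $W_k(p,x)$ depends only on the $U_z$ with $|z-x|\le Rk$, and is an $L$-Lipschitz function of them in the supremum norm.
\item[(ii)] If $g^k(\varphi)\le\varphi+km$ on $B(x,(j-1)Rk)$, then $g^{jk}(\varphi)(x)\le\varphi(x)+jkm$.
\item[(iii)] $|W_k(p,x)-W_k(q,x)|\le R|p-q|$.
\item[(iv)] $|g^{k+1}(\ell_p)-g^k(\ell_p)|\le C$. Hence $|W_k|\le C$, and $|W_k-W_{k'}|\le C(k'-k)/k'$ for $k\le k'$.
\item[(v)] $|W_k(p,x)-W_k(p,y)|\le C(|x-y|+1)/k$.
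\item[(vi)] $W_k(p,x)\ge\max_i|p_i|-C_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from (L1) and (L3) by induction. Under the hypothesis of (ii), part (i) gives $g^{jk}(\varphi)(x)\le g^{(j-1)k}(\varphi)(x)+km$, and we conclude by induction on $j$. Part (iii) follows from (i), since $\ell_p\le\ell_q+(p-q)\cdot x+Rk|p-q|$ on $B(x,Rk)$.

By (L1) and (L4), $|g(\ell_p)-\ell_p|\le C_0+R|p|$. Nonexpansiveness then gives (iv). If $|x-y|\le1$, then (L4) and (iv) give
\[
g^k(\ell_p)(y)\le g^{k+1}(\ell_p)(x)+C_0\le g^k(\ell_p)(x)+C .
\]
Summing along a path proves (v). Finally, (L4) gives $g(\ell_p)\ge\ell_p+\max_i|p_i|-C_0$, which iterates to (vi).
\end{proof}

The proof of (v) is the lattice form of the fact, central to \cite{GG}, that irreducibility bounds the super-eigenspaces $\{u: g(u)\le u+\mu\}$.

\subsection{A variance inequality}

We use the following theorem of Talagrand, \cite[Theorem~1.5]{Tal}. Give $\{0,1\}^n$ the uniform measure, and let $\Delta_i\psi$ be the change in $\psi$ caused by flipping the $i$th bit. There is a universal constant $\kappa$ such that, for every $\psi:\{0,1\}^n\to\R$,
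\begin{equation}\label{e-tal}
\Var\psi\le\kappa\sum_i\frac{\|\Delta_i\psi\|_2^2}{1+\log(\|\Delta_i\psi\|_2/\|\Delta_i\psi\|_1)} .
\end{equation}
Terms with $\Delta_i\psi=0$ are omitted.

\begin{lemma}\label{l-var}
Let $\psi:[0,1]^n\to[0,1]$ be Lipschitz, and let $0<\eta<1$. If $\EE|\partial_i\psi|\le\eta$ for all $i$, under the uniform measure, then
\[
\Var\psi\le\frac{8\kappa}{\log(1/\eta)}\sum_i\EE|\partial_i\psi| .
\]
\end{lemma}

\begin{proof}
Consider first a function $\psi:\{0,1\}^n\to[0,1]$ with $\|\Delta_i\psi\|_1\le\eta$ for all $i$. Write $a=\|\Delta_i\psi\|_1$ and $b=\|\Delta_i\psi\|_2$, so that $b^2\le a\le b$. If $b\ge a^{3/4}$, the $i$th term of the sum in \eqref{e-tal} is at most $4a/\log(1/\eta)$. Otherwise it is at most $b^2\le a\sqrt\eta\le a/\log(1/\eta)$. Hence
\begin{equation}\label{e-l1}
\Var\psi\le\frac{4\kappa}{\log(1/\eta)}\sum_i\|\Delta_i\psi\|_1 .
\end{equation}

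Now let $\psi$ be as in the statement, and expand each coordinate in binary. Flipping the $j$th digit of the $i$th coordinate moves that coordinate by $\pm2^{-j}$. Integrating $|\partial_i\psi|$ over the displacement gives
\[
\|\Delta_{ij}\psi\|_1\le2^{1-j}\,\EE|\partial_i\psi|\le\eta\qquad(j\ge1).
\]
These bounds persist for the conditional expectation of $\psi$ given the first $J$ digits of each coordinate. Apply \eqref{e-l1} to that function and let $J\to\infty$.
\end{proof}

\subsection{Concentration at a single scale}

\begin{proposition}\label{p-conc}
For all $A,\delta>0$ there is $\beta\in(0,1]$ such that, for all large $k$,
\[
\PP\Big(\sup_{|p|\le A,\ |x|\le k}|W_k(p,x)-h_k(p)|>\delta\Big)\le k^{-\beta}.
\]
\end{proposition}

\begin{proof}
Fix $p$ with $|p|\le A$. All estimates will be uniform in $p$. Let $r=\lceil\sqrt k\,\rceil$ and
\[
Z=r^{-d}\sum_{z\in\{1,\dots,r\}^d}W_k(p,z).
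\]
Then $\EE Z=h_k(p)$, and $|Z-W_k(p,0)|\le C/\sqrt k$ by Lemma~\ref{l-basic}(v). Both $Z$ and $W_k(p,0)$ are $L$-Lipschitz functions of finitely many $U_i$ in the supremum norm. Their gradients therefore have $\ell^1$ norm at most $L$ almost everywhere. By stationarity, for each site $i$,
\[
\EE|\partial_iZ|\le r^{-d}\sum_{z\in\Z^d}\EE|\partial_{i-z}W_k(p,0)|\le L/r .
\]

Let $M$ be a median of $Z$, let $G(t)=\PP(Z>t)$ and let $w=r^{-1/2}$. For $t\ge M$, put
\[
\psi=0\vee\big((Z-t)/w\big)\wedge1 .
\]
Almost everywhere, $\partial_i\psi=w^{-1}\partial_iZ$ on $\{t<Z<t+w\}$ and $\partial_i\psi=0$ elsewhere. Hence
\[
\EE|\partial_i\psi|\le Lw,\qquad
\sum_i\EE|\partial_i\psi|\le\frac Lw\big(G(t)-G(t+w)\big).
\]
On the other hand, $\Var\psi\ge\PP(\psi=0)\,\PP(\psi=1)\ge G(t+w)/2$. Since $w\le k^{-1/4}$, Lemma~\ref{l-var} with $\eta=Lw$ gives, for large $k$,
\[
G(t)\ge(1+cw\log k)\,G(t+w).
\]
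Iterate this $\lfloor\delta/w\rfloor$ times, starting from $t=M$. As $w\log k\to0$, we obtain $G(M+\delta)\le k^{-c\delta/2}$ for large $k$. The same argument applies to $-Z$. Since $Z$ is bounded, it follows that $|M-h_k(p)|\le\delta+o(1)$. Thus, for large $k$,
\[
\PP\big(|W_k(p,0)-h_k(p)|>3\delta\big)\le2k^{-c\delta/2}.
\]

By Lemma~\ref{l-basic}(iii) and (v), the supremum in the statement is within $\delta$ of a maximum over pairs $(p,z)$, with $z\in\Z^d$, whose number is bounded independently of $k$. A union bound proves the result with $4\delta$ in place of $\delta$.
\end{proof}

\section{Existence of the cycle time}\label{s-exist}

\subsection{Turning the slope}

Fix a local model and a non-empty, compact, convex set $P\subset\R^d$. The next lemma is deterministic. It says that a single bad region does little harm to any slope in $P$, provided that one slope in $P$ can cross it.

\begin{lemma}\label{l-turn}
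Let $k\ge1$, $n\ge6$ and $K$ be integers, with $T=nk$ and $K\ge n^3T$. Let $D=X\cap B(0,(R+1)K)$. Suppose that there are $m\in\R$, $x_0\in\R^d$ and $q\in P$ such that
\begin{itemize}
\item[(a)] $W_k(p,y)\le m$ for all $p\in P$ and all $y\in D\setminus B(x_0,RT)$;
\item[(b)] $W_T(q,y)\le m$ for all $y\in D$.
\end{itemize}
Then $W_K(p,x)\le m+C/\log n$ for all $p\in P$ and $|x|\le K$, where $C$ depends only on $P$ and the model.
\end{lemma}

\begin{proof}
Fix a smooth $\zeta:\R\to[0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Let
\[
\chi(y)=\zeta\Big(\frac{\log(|y|/3RT)}{\log n}\Big),\qquad\chi(0)=1.
\]
Then $\chi=1$ on $B(0,3RT)$ and $\chi=0$ outside $B(0,3RnT)$. Moreover,
\[
|y|\,|D\chi(y)|+|y|^2\,|D^2\chi(y)|\le C/\log n .
\]
Given $p\in P$, define the barrier
\[
\varphi(x)=p\cdot x+\chi(x-x_0)\,(q-p)\cdot(x-x_0).
\]
It differs from $\ell_q$ by a constant on $B(x_0,3RT)$. Everywhere on $\R^d$ it satisfies
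\begin{equation}\label{e-phi}
|\varphi-\ell_p|\le CnT,\qquad
\operatorname{dist}(D\varphi,P)\le\frac C{\log n},\qquad
|D^2\varphi|\le\frac CT .
\end{equation}
The middle estimate holds because $p+\chi\,(q-p)\in P$, by convexity.

We claim that, with $m'=m+C/\log n$,
\begin{equation}\label{e-super}
g^T(\varphi)(x)\le\varphi(x)+Tm'\qquad\text{whenever } x\in X\text{ and }X\cap B(x,RT)\subset D .
\end{equation}
If $|x-x_0|\le2RT$, then $\varphi-\ell_q$ is constant on $B(x,RT)$. By Lemma~\ref{l-basic}(i), $g^T(\varphi)(x)=\varphi(x)+TW_T(q,x)$, and (b) applies.

If $|x-x_0|>2RT$, then (a) applies at every $y\in X\cap B(x,RT)$. For such $y$, choose $p'\in P$ within $C/\log n$ of $D\varphi(y)$. By \eqref{e-phi} and Taylor's formula, for $z\in B(y,Rk)$,
\[
\varphi(z)\le\varphi(y)+p'\cdot(z-y)+\frac{Ck}{\log n}+\frac{Ck^2}{T}.
\]
Since $k/T=1/n$, Lemma~\ref{l-basic}(i) gives
\[
g^k(\varphi)(y)\le\varphi(y)+kW_k(p',y)+Ck/\log n\le\varphi(y)+km' .
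\]
Lemma~\ref{l-basic}(ii), with $j=n$, now proves the claim.

Let $|x|\le K$ and $j=\lfloor K/T\rfloor\ge n^3$. The claim applies at every point of $B(x,(j-1)RT)$. By Lemma~\ref{l-basic}(ii) again, $g^{jT}(\varphi)(x)\le\varphi(x)+jTm'$. The first estimate in \eqref{e-phi} and nonexpansiveness give
\[
W_{jT}(p,x)\le m'+Cn/j\le m'+C/n^2 .
\]
Finally, $|W_K-W_{jT}|\le CT/K\le C/n^3$, by Lemma~\ref{l-basic}(iv).
\end{proof}

\subsection{Induction on scales}

Define
\[
a(P)=\limsup_{k\to\infty}\ \min_{p\in P}h_k(p),\qquad
b(P)=\liminf_{k\to\infty}\ \max_{p\in P}h_k(p).
\]

\begin{proposition}\label{p-key}
For every non-empty, compact, convex $P\subset\R^d$,
\[
a(P)\wedge b(P)\ \le\ \liminf_{k\to\infty}\min_Ph_k\ \le\ \limsup_{k\to\infty}\max_Ph_k\ \le\ a(P)\vee b(P).
\]
\end{proposition}

\begin{proof}
We prove the last inequality. Let $\mu>a(P)\vee b(P)$, and put
\[
\pi(k,m)=\PP\big(W_k(p,x)>m\text{ for some }p\in P\text{ and some }|x|\le k\big).
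\]
Apply Proposition~\ref{p-conc} with $0<\delta<\mu-(a(P)\vee b(P))$. We obtain $\beta\in(0,1]$ with two properties.
\begin{itemize}
\item[(B)] There are arbitrarily large $k$ with $\pi(k,\mu)\le k^{-\beta}$.
\item[(A)] For every large $T$ there is a deterministic $q_T\in P$ with
\[
\PP\big(W_T(q_T,x)>\mu\text{ for some }|x|\le T\big)\le T^{-\beta}.
\]
\end{itemize}
Let $\alpha=\beta/(20d)$. From here on, constants may also depend on $\alpha$.

\emph{One step.} We claim that for all large $k$, all $m\ge\mu$ and all integers $K\in[k^{1+\alpha},k^{1+3\alpha}]$,
\begin{equation}\label{e-step}
\pi(k,m)\le k^{-\beta/2}\quad\Longrightarrow\quad\pi\big(K,\ m+C/\log k\big)\le K^{-\beta/2}.
\end{equation}
Put $n=\lfloor k^{\alpha/4}\rfloor$ and $T=nk$, so that $K\ge n^3T$. Let $D$ be as in Lemma~\ref{l-turn}. Call a point $y$ \emph{bad} if $W_k(p,y)>m$ for some $p\in P$.

Cover $D$ by at most $Ck^{3\alpha d}$ balls of radius $k$ centred in $\Z^d$. Each contains a bad point with probability at most $k^{-\beta/2}$. By Lemma~\ref{l-basic}(i), these events are independent for two balls whose centres are more than $2(R+1)k$ apart. Hence the probability that $D$ contains two bad points more than $(2R+4)k$ apart is at most $Ck^{6\alpha d-\beta}$. If there are no two such points, then all bad points of $D$ lie in one ball of radius $(2R+4)k\le RT$. This is hypothesis (a) of Lemma~\ref{l-turn}.

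Next, cover $D$ by at most $Ck^{3\alpha d}$ balls of radius $T$ centred in $\Z^d$. By (A), and since $m\ge\mu$, hypothesis (b) with $q=q_T$ fails with probability at most $Ck^{3\alpha d-\beta}$.

Lemma~\ref{l-turn} therefore gives
\[
\pi(K,\ m+C/\log k)\le Ck^{6\alpha d-\beta}=Ck^{-7\beta/10}.
\]
Since $\alpha\le1/20$, we have $K^{-\beta/2}\ge k^{-23\beta/40}$. This proves \eqref{e-step} for large $k$.

\emph{All steps.} Choose a large $k_0$ as in (B). Every integer $K\ge k_0^{1+\alpha}$ is the last term of a sequence of integers $k_0<k_1<\dots<k_J=K$ with
\[
k_j^{1+\alpha}\le k_{j+1}\le k_j^{1+3\alpha}.
\]
Indeed, if $K\le k_0^{1+3\alpha}$, one step suffices. Otherwise, take $\lfloor K^{1/(1+\alpha)}\rfloor$ as the preceding term and repeat. That term is at least $k_0^{1+\alpha}$, because $1+3\alpha>(1+\alpha)^2$ and $k_0$ is large.

Apply \eqref{e-step} along this sequence, starting from $m=\mu$. The total increase in $m$ is at most
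\[
\sum_{j<J}\frac C{\log k_j}\le\frac{C}{\log k_0}\sum_{j\ge0}(1+\alpha)^{-j}=:\varepsilon_0 .
\]
Thus $\pi(K,\mu+\varepsilon_0)\le K^{-\beta/2}$ for all large $K$. Since $W_K$ is bounded,
\[
\limsup_{K\to\infty}\max_Ph_K\le\mu+\varepsilon_0 .
\]
Let $k_0\to\infty$, so that $\varepsilon_0\to0$, and then let $\mu$ decrease to $a(P)\vee b(P)$.

\emph{The dual inequality.} The argument above, including Lemma~\ref{l-turn}, used only stationarity, Lemma~\ref{l-basic}(i)--(iv) and the conclusion of Proposition~\ref{p-conc}. All of these hold for the dual function $u\mapsto-g(-u)$, whose field is $-W_k(-p,x)$. Applying the argument to that function and to the set $-P$ proves the first inequality.
\end{proof}

\subsection{Convergence for local models}

\begin{proposition}\label{p-local}
For a local model, $h(p)=\lim_kh_k(p)$ exists for every $p$. Almost surely, $\sup_{|x|\le Ak}|W_k(p,x)-h(p)|\to0$ for every $A>0$.
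\end{proposition}

\begin{proof}
Let $P_r$ be the closed ball of radius $r\ge0$ about $p$. By Lemma~\ref{l-basic}(iii), $a(P_r)$ and $b(P_r)$ are continuous in $r$. At $r=0$,
\[
a(P_0)=\limsup_kh_k(p)\ \ge\ \liminf_kh_k(p)=b(P_0).
\]
As $r$ grows, $a(P_r)$ does not increase, while $b(P_r)\to\infty$ by Lemma~\ref{l-basic}(vi). Hence $a(P_r)=b(P_r)$ for some $r$. For this ball, the two ends of the chain in Proposition~\ref{p-key} agree. Since $p\in P_r$, the sequence $h_k(p)$ converges.

Fix $A$ and $\delta>0$. Proposition~\ref{p-conc} and a covering of $B(0,Ak)$ show that
\[
\PP\Big(\sup_{|x|\le Ak}|W_k(p,x)-h_k(p)|>\delta\Big)=O(k^{-\beta}).
\]
This is summable along $k_j=\lfloor(1+\delta)^j\rfloor$. For $k_j\le k\le k_{j+1}$ and $j$ large, $|W_k-W_{k_{j+1}}|\le C\delta$ by Lemma~\ref{l-basic}(iv). By the Borel-Cantelli lemma, the upper limit of $\sup_{|x|\le Ak}|W_k(p,x)-h(p)|$ is almost surely at most $C\delta$. Let $\delta\to0$ and $A\to\infty$ along sequences.
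\end{proof}

\subsection{Approximation by local models}\label{s-approx}

Let $f$ be a random topical function whose orbit $u_k=f_\omega^k(\ell_p)$ stays in $\Lip_\Lambda$. Fix $\varepsilon>0$. The triples $(\omega,u,x)$ with $x\in X\cap[0,1]^d$, $u\in\Lip_\Lambda$ and $u(x)=0$ form a compact set. By (T1)--(T3) there are therefore constants $C_1$, $R\ge d$ and $\eta>0$ such that, for all $u,v\in\Lip_\Lambda$ and $x\in X$,
\begin{gather}
|f_\omega(u)(x)-u(x)|\le C_1,\label{e-bdd}\\
|f_\omega(u)(x)-f_{\omega'}(v)(x)|\le\varepsilon ,\label{e-uc}
\end{gather}
the second inequality holding whenever $u=v$ on $B(x,R)$ and $\operatorname{dist}(\omega_z,\omega'_z)\le\eta$ for all $|z-x|\le R$.

For a locally bounded function $u$, define
\[
u^x(y)=\inf\{u(z)+\Lambda|y-z| : z\in X\cap B(x,R)\}.
\]
Then $u^x\in\Lip_\Lambda$. The map $u\mapsto u^x$ is monotone, commutes with the addition of constants and depends only on the values of $u$ on $B(x,R)$. If $u\in\Lip_\Lambda$, then $u^x=u$ on $B(x,R)$. For a configuration $\xi\in\Omega^{\Z^d}$, let $\xi^x$ agree with $\xi$ on $B(x,R)$ and take a fixed value elsewhere.

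Let $\rho$ be a Lipschitz map from $[0,1]$ to the probability vectors on a finite subset of $\Omega$. Given $U$, let $\xi$ have independent coordinates, $\xi_z$ having law $\rho(U_z)$. Write $\EE_\xi$ for the expectation over $\xi$ alone, and set
\begin{equation}\label{e-g}
g_U(u)(x)=\Big(\EE_\xi\,f_{\xi^x}(u^x)(x)\Big)\ \vee\ \Big(\sup_{|y-x|\le1}u(y)-C_1-\Lambda\Big).
\end{equation}

\begin{lemma}\label{l-model}
The function $g$ is a local model. For $u\in\Lip_\Lambda$, the maximum in \eqref{e-g} is attained by the first term.
\end{lemma}

\begin{proof}
Properties (L1) and (L2) follow from (T1), (T2) and the properties of $u^x$. By \eqref{e-bdd}, $f_{\xi^x}(u^x)(x)$ lies within $C_1$ of $u^x(x)$, whatever $\xi$ may be. The law of $\xi^x$ is Lipschitz in total variation as a function of the $U_z$ with $|z-x|\le R$. This gives (L3). Property (L4) follows from \eqref{e-bdd} and the second term. If $u\in\Lip_\Lambda$, the first term is at least $u(x)-C_1$ and the second is at most $u(x)-C_1$.
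\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Choose a maximal subset of $\Omega$ whose points are at least $\eta/4$ apart. It is finite; call its points centres. Partition $\Omega$ into Borel cells by assigning each point to a nearest centre. Every point is then within $\eta/4$ of its centre. Every cell contains an open ball, and so has positive probability.

The open balls of radius $\eta/4$ about the centres cover the connected space $\Omega$. Hence there is a sequence $c_1,\dots,c_J$ which lists every centre at least once and in which consecutive terms are within $\eta/2$ of each other. Divide $[0,1]$ into consecutive intervals $I_1,\dots,I_J$ of positive length, so that the intervals belonging to each centre have total length equal to the probability of its cell. We can then couple $\omega_z$ with $U_z$, independently at each site, so that $\omega_z$ lies in the cell of $c_j$ whenever $U_z\in I_j$.

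Let $\rho$ be the Dirac mass at $c_j$ at the midpoint of $I_j$. Interpolate linearly between midpoints and extend by constants at the two ends. If $U_z\in I_j$, then $\xi_z$ is one of $c_{j-1},c_j,c_{j+1}$, so that $\operatorname{dist}(\xi_z,\omega_z)\le\eta$. By \eqref{e-uc} and Lemma~\ref{l-model},
\[
|g_U(u)-f_\omega(u)|\le\varepsilon\qquad\text{for all }u\in\Lip_\Lambda .
\]
Apply this to each $u_k$. Since $g_U$ is nonexpansive, $|g_U^k(\ell_p)-u_k|\le k\varepsilon$ for all $k$.

Let $h_\varepsilon$ be the limit given by Proposition~\ref{p-local} for $g$. Almost surely, for every $A$,
\[
\limsup_{k\to\infty}\ \sup_{|x|\le Ak}\Big|\frac{u_k(x)-p\cdot x}k-h_\varepsilon\Big|\le\varepsilon .
\]
This event involves $\omega$ alone. It follows that $|h_\varepsilon-h_{\varepsilon'}|\le\varepsilon+\varepsilon'$, so $h_\varepsilon$ has a limit $h(p)$ as $\varepsilon\to0$. This limit satisfies \eqref{e-main}.
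\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-two}]
Exchanging $0$ and $1$ if necessary, assume that $f$ is nondecreasing in $\omega$. Realise the medium of density $\theta$ as $\omega^\theta_z=\mathbf 1_{\{U_z\le\theta\}}$. Let $h^+(\theta)$ be the least constant which almost surely bounds from above, for every $A$,
\[
\limsup_{k\to\infty}\ \sup_{|x|\le Ak}\frac{f^k_{\omega^\theta}(\ell_p)(x)-p\cdot x}{k}.
\]
Define $h^-(\theta)$ dually. Both are finite by \eqref{e-bdd}, and $h^-(\theta)\le h^+(\theta)$. Equality is the desired conclusion.

Let $\theta<\theta'$. Take $\rho(s)$ to be the Dirac mass at $1$ for $s\le\theta$ and at $0$ for $s\ge\theta'$, with linear interpolation in between. Then $\omega^\theta\le\xi\le\omega^{\theta'}$. By \eqref{e-uc} and Lemma~\ref{l-model},
\[
f_{\omega^\theta}(u)-\varepsilon\le g_U(u)\le f_{\omega^{\theta'}}(u)+\varepsilon\qquad\text{for all }u\in\Lip_\Lambda .
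\]
Apply these inequalities along the two orbits of $f$ and use the monotonicity of $g_U$. We obtain
\[
f^k_{\omega^\theta}(\ell_p)-k\varepsilon\le g_U^k(\ell_p)\le f^k_{\omega^{\theta'}}(\ell_p)+k\varepsilon .
\]
Proposition~\ref{p-local} gives $h^+(\theta)\le h^-(\theta')+2\varepsilon$, and $\varepsilon$ is arbitrary. The open intervals $(h^-(\theta),h^+(\theta))$ are therefore pairwise disjoint. Only countably many of them are non-empty.
\end{proof}

\subsection{Irreducible functions on the lattice}

\begin{proof}[Proof of Theorem~\ref{t-pf}]
Put $f_\omega=\log\circ F_\omega\circ\exp$. For $u\in\Lip$, the function $f_\omega(u)-u$ is bounded, so $f_\omega(u)\in\Lip$. Properties (T1)--(T3) are clear. Since $f_\omega(0)\le C$, we have $f_\omega^{k+1}(0)\le f^k_\omega(0)+C$. With \eqref{e-irr}, this gives, for $|x-x'|\le1$,
\begin{equation}\label{e-lip}
f_\omega^k(0)(x')\le f_\omega^{k+1}(0)(x)-\log c\le f_\omega^k(0)(x)+C-\log c .
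\end{equation}
The orbit of $0$ is thus bounded. Theorem~\ref{t-main} gives the first assertion, with $\lambda=e^{h(0)}$.

Let $\tilde f$ be the corresponding function on the torus of side $n$, and let $u$ satisfy $\tilde f(u)=u+\log\lambda_n$. Compare $0$ with $u-\max u$ and with $u-\min u$, and iterate. Evaluating at a maximum and at a minimum of $u$ gives
\[
\min_x\tilde f^k(0)(x)\le k\log\lambda_n\le\max_x\tilde f^k(0)(x).
\]
Take $k=\lfloor n/3R\rfloor$. The sites on which $\tilde f^k(0)(x)$ depends are distinct modulo $n$, so this variable has the same law as $f_\omega^k(0)(0)$. By \eqref{e-lip}, for each $\delta>0$, the minimum and maximum are within $\delta k$ of those over a set of points whose size is bounded independently of $n$. Hence $\log\lambda_n\to h(0)$ in probability.
\end{proof}

\subsection{Homogenisation}

Let $u_p(t,x)$ solve \eqref{e-hj} with $\varepsilon=1$ and initial datum $\ell_p$. We use three known facts, valid under either (a) or (b), for which see Davini and Kosygina, \cite{DK}. The viscous case of the second rests on estimates of Armstrong and Tran, \cite{AT}.
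\begin{itemize}
\item[(F1)] The Cauchy problem is well posed for uniformly continuous data, and the comparison principle holds.
\item[(F2)] $u_p(t,\cdot)$ is Lipschitz, with a constant which is uniform in $t$, in $\omega$ and for bounded $p$.
\item[(F3)] Fix $\omega$, and let $\overline H$ be continuous and coercive. Suppose that, for every $p$, $\varepsilon u_p(t/\varepsilon,x/\varepsilon)\to p\cdot x-t\overline H(p)$ locally uniformly. Then, for every uniformly continuous datum, $u^\varepsilon$ converges locally uniformly to the solution of $\partial_tu+\overline H(Du)=0$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t-hj}]
Fix $p$ and let $\Lambda$ be the constant in (F2). Let $\Pi$ be the projection of $\R^d$ onto $B(0,\Lambda)$, and put $\tilde H(q,x,\omega)=H(\Pi q,x,\omega)$. This Hamiltonian is bounded and globally Lipschitz in $(q,x)$. The equation
\[
\partial_tu-\sigma\Delta u+\tilde H(Du,x,\omega)=0
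\]
is therefore well posed for Lipschitz data. Let $f_\omega$ be its time-one map.

Comparison with translates shows that $f_\omega$ maps $\Lip_{\Lambda'}$ into $\Lip_{\Lambda'+C}$ for every $\Lambda'$. Comparison and uniqueness give (T1) and (T2). The stability of viscosity solutions under locally uniform convergence gives (T3). By (F2), $u_p$ solves the truncated equation, so $f_\omega^k(\ell_p)=u_p(k,\cdot)$ and the orbit of $\ell_p$ is bounded. If $H$ is monotone in $\omega$, then so is $f_\omega$.

Apply Theorem~\ref{t-main} or Theorem~\ref{t-two} for every rational $p$, and set $\overline H(p)=-h(p)$. In the two-phase case this excludes countably many densities in all. For bounded $p$ and $q$, comparison and (F2) give
\begin{gather*}
|u_p(t,x)-u_p(s,x)|\le C|t-s|,\\
|u_p(t,x)-u_q(t,x)-(p-q)\cdot x|\le Ct|p-q| .
\end{gather*}
By the first estimate and \eqref{e-main}, almost surely, $\varepsilon u_p(t/\varepsilon,x/\varepsilon)\to p\cdot x-t\overline H(p)$ locally uniformly for every rational $p$. By the second, $\overline H$ extends to a locally Lipschitz function on $\R^d$, and the convergence holds for all $p$ on the same event. Comparison also gives $\overline H(p)\ge\inf_{x,\omega}H(p,x,\omega)$, so that $\overline H$ is coercive. Fact (F3) completes the proof.
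\end{proof}

\end{document}
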